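\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\A{\mathcal A}
\def\F{\mathcal F}
\def\J{\mathcal J}
\def\O{\mathcal O}
\def\U{\mathcal U}
\def\W{\mathcal W}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\m{\mathfrak m}
\def\e{\varepsilon}
\def\ad{\operatorname{ad}}
\def\tr{\operatorname{tr}}
\def\gr{\operatorname{gr}}
\def\diag{\operatorname{diag}}

\begin{document}

\title[Periodic data rigidity]{Periodic data rigidity of Anosov diffeomorphisms without rigid foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study conjugacies between $C^\infty$ transitive Anosov diffeomorphisms that preserve the eigenvalues at periodic points. We show that such a conjugacy is $C^\infty$ unless the diffeomorphisms preserve, on an open dense set, a smooth foliation whose leaves carry an invariant rigid geometric structure. The affine fibers in de la Llave's counterexamples form such a foliation. The result holds on any manifold and in any dimension. It requires no bunching, no dominated splitting, and no closeness to an algebraic model. In the proof, holonomies are replaced by a Lie algebra of formal vector fields built from homoclinic orbits. We also prove an extension theorem for invariant sub-bundles of smooth cocycles that need not be fiber bunched.
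\end{abstract}

\maketitle

\section{Introduction}

A conjugacy between two Anosov diffeomorphisms is usually only H\"older continuous. The derivatives of the return maps at periodic points are the basic obstructions to its smoothness, and a central problem in rigidity theory is to decide when they are the only ones.

\begin{definition}
Let $h$ be a homeomorphism such that $h\circ f=g\circ h$. We say that $h$ \emph{preserves the periodic data} if $D_pf^n$ and $D_{h(p)}g^n$ have the same characteristic polynomial whenever $f^np=p$.
\end{definition}

On surfaces this condition implies smoothness of $h$, by the work of de la Llave, Marco and Moriy\'on, see \cite{L}. In higher dimensions it does not. De la Llave \cite{L} considered the skew products
\begin{equation}\label{dlL}
f(x,y)=(L_1x,\;L_2y+\varphi(x)),\qquad (x,y)\in\T^2\times\T^2,
\end{equation}
over hyperbolic automorphisms. They have the same periodic data as $L_1\times L_2$, but for suitable $L_1$, $L_2$ and $\varphi$ they are not $C^1$ conjugate to it.

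The case when one of the two maps is a toral automorphism is now well understood. It is closely tied to the cohomology of linear cocycles. Sadovskaya \cite{S} proved that fiber bunched cocycles with equal periodic data are cohomologous, and applied her results to the derivative cocycle. Rigidity of irreducible automorphisms was obtained in increasing generality in \cite{G,GKS,DG,KS}, and in full by Wang \cite{W}.

Much less is known when both maps are nonlinear. There are positive results near automorphisms of $\T^3$ \cite{GG,GRH,MP}, near certain automorphisms in higher dimensions \cite{G,GRH}, and for generic maps near the examples \eqref{dlL} \cite{GL}. These arguments use a dominated splitting or a bunching condition, which makes suitable holonomies regular enough to be differentiated. A general Anosov diffeomorphism has neither property.

In this paper we treat arbitrary $C^\infty$ transitive Anosov diffeomorphisms. The map \eqref{dlL} preserves the foliation by the tori $\{x\}\times\T^2$, together with the affine structure on its leaves. We prove that a feature of this kind is present in \emph{every} counterexample: if the periodic data does not determine $f$, then on an open dense set $f$ preserves a smooth foliation with a rigid geometric structure on the leaves.

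The proof draws on several earlier ideas. Homoclinic orbits of one periodic point were used to study cocycles in \cite{S,CL}, and asymptotic expansions along orbits shadowing them were used for three-dimensional flows in \cite{GLRH}. Taking the Zariski closure of jets is the idea behind Malgrange's Galois groupoid \cite{M,CR}, which is defined for analytic and algebraic systems. We construct an analogue for smooth hyperbolic systems. Our treatment of its Lie algebra is inspired by Guillemin \cite{Gu}, and our extension theorem combines the ideas of Journ\'e \cite{J} and Campanato \cite{Ca}.

Section 2 contains the statements and Section 3 the proofs. In Section 4 we check that diffeomorphisms with rigid foliations are exceptional.

\section{Statement of results on smooth conjugacy}

\noindent{\bf Anosov diffeomorphisms.} We use the standard theory as presented in \cite{KH}. We write $E^s$, $E^u$ for the stable and unstable bundles and $W^s$, $W^u$ for the foliations. A transitive Anosov diffeomorphism of a connected manifold is topologically mixing. Hence the forward images of any open piece of an unstable leaf become dense, and they eventually cross any given open piece of a stable leaf.

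\medskip
\noindent{\bf Standing assumptions.} {\it The maps $f$ and $g$ are $C^\infty$ transitive Anosov diffeomorphisms of closed connected $d$-dimensional manifolds $M$ and $M'$, and $h:M\to M'$ is a homeomorphism with $h\circ f=g\circ h$.} Smooth means $C^\infty$.

\medskip
For a smooth foliation $\F$, let $J^n\F$ be the bundle of $n$-jets, taken along the leaves, of vector fields tangent to the leaves.

\begin{definition}\label{rigid}
A \emph{rigid foliation} on an open set $\U\subset M$ is a smooth foliation $\F$ with $1\le\dim\F\le d$, together with a smooth sub-bundle $\mathcal R\subset J^n\F$ for some $n\ge1$, such that the projection $\mathcal R\to T\F$ is surjective and the projection $\mathcal R\to J^{n-1}\F$ is injective.
\end{definition}

For $n=1$, such an $\mathcal R$ is the same as an affine connection on the leaves. In general it is a rigid geometric structure on the leaves in the sense of Gromov \cite{Gr}. Indeed, suppose that a local diffeomorphism of a leaf preserves $\mathcal R$ and has the form $x+a(x)+\dots$, with $a$ homogeneous of degree $n+1$. It changes the $n$-jet of a vector field with value $v$ by $\partial_va$, so the two conditions on $\mathcal R$ force $a=0$.

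\begin{theorem}\label{main}
Suppose that $h$ preserves the periodic data. Then either $h$ is a $C^\infty$ diffeomorphism, or $f$ preserves a rigid foliation on an open dense $f$-invariant subset of $M$.
\end{theorem}

By symmetry, if $h$ is not a $C^\infty$ diffeomorphism then $g$ also preserves a rigid foliation. The next statement has a hypothesis on $f$ alone.

\begin{corollary}
Suppose that there is no open dense invariant set on which $f$ preserves a rigid geometric structure or a smooth foliation of dimension strictly between $0$ and $d$. Then every conjugacy from $f$ to a $C^\infty$ Anosov diffeomorphism that preserves the periodic data is a $C^\infty$ diffeomorphism.
\end{corollary}

The examples \eqref{dlL} show that the second alternative in Theorem \ref{main} cannot be omitted. The alternatives are not exclusive, since every toral automorphism preserves a connection. In particular, the theorem does not settle whether all nonlinear Anosov diffeomorphisms of a torus with irreducible linear part are determined by their periodic data. It reduces that question to the maps with a rigid foliation.

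The foliation is first constructed formally, along the stable and unstable manifolds of a periodic point. To extend it we use the following result on cocycles, which assumes no fiber bunching.

\begin{proposition}\label{extension}
Let $\A$ be a smooth linear cocycle over $f$ on a vector bundle, and let $\ell\ge0$. There is an integer $L=L(f,\A,\ell)$ with the following property.

Let $D^-$ be an open disc in an unstable leaf and $D^+$ an open disc in a stable leaf. Let $E^\pm$ be smooth sub-bundles of the same rank over neighborhoods of $D^\pm$ in $M$. Suppose that $\A^j$ takes the $L$-jet of $E^-$ at $z$ to the $L$-jet of $E^+$ at $f^jz$ whenever $z\in D^-$, $f^jz\in D^+$ and $j\ge0$.

Then for each $z_0\in D^-$ there is a smooth $\A$-invariant sub-bundle, over an open dense invariant set containing $z_0$, which has the same $\ell$-jet as $E^-$ at all points of $D^-$ near $z_0$.
\end{proposition}

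\section{Proofs}

\noindent{\bf Outline of the proof of Theorem \ref{main}.}
We work with $F=f\times g$ near the graph $\Gamma$ of $h$. We consider the jets of iterates of $F$ along homoclinic orbits in $\Gamma$, and the polynomial identities that they satisfy. A dimension count shows that the tangent space to the resulting variety is a Lie algebra $\g$ of pairs of formal vector fields. If the values of these fields span a space of dimension $d$, then $h$ is smooth. If they span a larger space, the periodic data forces the $f$-component of $\g$ to have finite type in some direction. This gives a formal rigid foliation, which we extend by Proposition \ref{extension}.

\subsection{Passage near a periodic point}
We fix a periodic point $p$ of $f$, of period $n_0$.

\begin{lemma}\label{normal}
In suitable smooth coordinates centered at $p$ we have $f^{n_0}=A\Psi$ near $0$. Here $A=\diag(e^{\lambda_i})$ with real $\lambda_i\ne0$, the smooth map $\Psi:\R^d\to\R^d$ commutes with $A^\tau$ for all $\tau\in\R$, and all eigenvalues of $D\Psi(0)$ have modulus one.
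\end{lemma}

\begin{proof}
Let $A$ be the positive part in the Jordan decomposition of $D_pf^{n_0}$, written in an eigenbasis. The Poincar\'e--Dulac procedure removes from the Taylor series of $f^{n_0}$ all terms $x^\alpha e_i$ with $\langle\alpha,\lambda\rangle\ne\lambda_i$. By Dickson's lemma, the remaining series is a finite sum $\sum\hat a_j(m_1,\dots,m_l)\,v_j$, where the $m_i$ are $A$-invariant monomials, the $v_j$ are $A$-equivariant monomial maps, and the $\hat a_j$ are formal series. Replacing the $\hat a_j$ by smooth functions with these Taylor series gives a map commuting with all $A^\tau$. By the Sternberg--Chen theorem \cite{Ch}, hyperbolic germs with the same Taylor series are smoothly conjugate.
\end{proof}

We choose such coordinates for $g$ at $h(p)$ as well. From now on $A$ and $\Psi$ denote the product maps on $V=\R^d\times\R^d$, so that $\Phi=F^{n_0}=A\Psi$ near $0$. We write $V=V^s\oplus V^u$ according to the signs of the $\lambda_i$. Locally these subspaces are the stable and unstable manifolds of $0$. All maps and vector fields on $V$ below are products of an $f$-component and a $g$-component, indicated by subscripts.

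If a local diffeomorphism $\gamma$ takes $V^u$ to a direction transverse to $V^s$, then its graph can be parametrized by the initial stable and the final unstable coordinates:
\begin{equation}\label{cross}
\gamma\big(s,U(s,u)\big)=\big(S(s,u),u\big).
\end{equation}
We call $(S,U)$ the \emph{cross form} of $\gamma$. We fix a small box $B=B^s\times B^u$. For every $n$, the orbit segments of $\Phi$ of length $n$ contained in $B$ define a cross form $X_n$ of $\Phi^n$ on all of $B$. Set
$$Q=\diag(q^{|\lambda_i|}),\qquad t=\diag(q^{-\lambda_i}).$$
For $q=e^{-n}$ we have $t=A^n$, and $Q$ is its cross form.

We say that a sequence \emph{has an expansion} if it has an asymptotic series $\sum_ia_i(n)e^{-\nu_in}$, where $\nu_i\uparrow+\infty$ and each $a_i$ is a finite linear combination of sequences $n^j\omega^n$ with $|\omega|=1$. A nonzero combination of this kind does not tend to zero, so the expansion is unique. Its \emph{formal value} is $\sum_ia_i(0)q^{\nu_i}$. Taking formal values respects sums and products.

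\begin{lemma}\label{passage}
The map $X_n(x)$, its derivatives, and the derivative $D\Phi^n$ along the corresponding orbit segment have expansions, uniformly in $x\in B$, with coefficients polynomial in $x$. The formal values of $X_n(x)$ and $D\Phi^n$ are $Qx$ and $t$.
\end{lemma}

\begin{proof}
Let $x_0,\dots,x_n$ be an orbit segment in $B$, and let $y_j=A^{n/2-j}x_j$. Then $y_{j+1}=\Psi(y_j)$, and the middle point $y_{[n/2]}$ is exponentially small in $n$. Orbits of the flow $A^\tau$ meet round balls in intervals, so the local inverse of $\Psi$ commutes with the flow, and $\Psi$ is injective on $\bigcup_\tau A^\tau B$. Since $D\Psi(0)$ has unimodular eigenvalues, it follows that all the $y_j$ are exponentially small in $n$.

On an exponentially small ball, each derivative of $\Psi^n$ is $O(e^{\e n})$ for every $\e>0$, and $D\Psi^n$ is exponentially close to the block diagonal matrix $D\Psi(0)^n$. Hence $\Psi^n$ has a cross form $Y_n$ there, with the same bounds. With $q=e^{-n}$,
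$$X_n(x)=Q^{1/2}\,Y_n(Q^{1/2}x),\qquad D\Phi^n(x_0)=A^{n/2}\,D\Psi^n(y_0)\,A^{n/2}.$$
The Taylor coefficients of $\Psi^n$ and $Y_n$ at $0$ are combinations of sequences $n^j\omega^n$ with $|\omega|=1$, and at $n=0$ they are those of the identity. Taylor's formula completes the proof.
\end{proof}

\subsection{Excursions}
An \emph{excursion} is the germ $\gamma$ of an iterate $F^j$, $j\ge0$, at a point of $\Gamma$ that lies in the interior of $B^u\subset V^u$ and is mapped into the interior of $B^s\subset V^s$. These two points are its \emph{source} and \emph{target}. By transversality of $E^s$ and $E^u$, the germ has a cross form near $0$. We call the Taylor coefficients of $(S,U)$ at $0$ the \emph{coordinates} of $\gamma$. The coordinates of order zero are the target and the source.

\begin{definition}
A \emph{formal excursion} over a field $k\supset\R$ is a formal power series $(S,U)$ over $k$, of product form, such that $\partial_sS(0)$ and $\partial_uU(0)$ are invertible, and whose coordinates satisfy every real polynomial identity satisfied by the coordinates of all excursions.
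\end{definition}

By \eqref{cross}, a formal excursion defines an invertible formal map $\gamma$ from a formal neighborhood of its source to one of its target. An ultraproduct of formal excursions is again a formal excursion. We write $\R(\gamma)$ for the field generated by the coordinates. Two formal excursions are \emph{independent} if these fields are algebraically independent over $\R$. After enlarging $k$, any formal excursion has a copy independent of the original field.

Let $K$ be the field of series $\sum a_iq^{\nu_i}$ with $a_i\in k$ and real $\nu_i\uparrow+\infty$. Let $\mathfrak o$ and $\m$ consist of the series with nonnegative and with positive exponents, respectively. A power series over $k$ centered at $x_0$ can be re-expanded at any point $x\equiv x_0 \pmod \m$.

Given formal excursions $\gamma_i=(S_i,U_i)$ over $k$, we define $\gamma_2t\gamma_1$ over $K$ as follows. The equation
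\begin{equation}\label{junction}
(b,a)=Q\big(S_1(s,a),\,U_2(b,u)\big)
\end{equation}
has a unique solution $a(s,u)$, $b(s,u)$ with coefficients in $\m$, found by iteration. The composition has cross form $(S_2(b,u),U_1(s,a))$. In the same way, one equation \eqref{junction} at each junction determines a fixed point of $t\gamma_j\cdots t\gamma_1$. We call the derivative at this point the \emph{return matrix} of the cycle $\gamma_1,\dots,\gamma_j$.

\begin{lemma}\label{compose}
{\rm(a)} The composition $\gamma_2t\gamma_1$ is a formal excursion over $K$.

{\rm(b)} If $h$ preserves the periodic data, then the return matrix $R=R_f\times R_g$ of any cycle of formal excursions satisfies $\tr R_f=\tr R_g$.
\end{lemma}

\begin{proof}
First let the $\gamma_i$ be true excursions, and replace $Q$ by $X_n$ in \eqref{junction}. For large $n$ the equations are contracting. They describe the germ $\gamma_2\Phi^n\gamma_1$ in (a) and a periodic orbit of $F$ in (b). This orbit lies in $\Gamma$. Indeed, as $n\to\infty$ it shadows a pseudo-orbit in $\Gamma$ arbitrarily well, so by expansiveness its $g$-component is the $h$-image of its $f$-component. Thus we obtain a true excursion in (a), and equal traces in (b).

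By Lemma \ref{passage} and Taylor's formula, the iteration shows that the coordinates of $\gamma_2\Phi^n\gamma_1$ and the entries of the return matrix have expansions. Their formal values are the quantities computed with $t$. So the required identities hold for true excursions.

The coefficient of each power of $q$ in these identities is a universal polynomial in the coordinates of the $\gamma_i$ and the inverses of $\det\partial_uU_i(0)$. Clearing denominators, and replacing the $\gamma_i$ by formal excursions one at a time, we obtain the identities in general.
\end{proof}

\subsection{The Lie algebra of excursions}
All derivations of fields are taken over $\R$. A derivation $\partial$ of $k$ acts on series centered at $x_0$ by the rule $\partial x=0$, that is,
$$\partial\sum a_\alpha(x-x_0)^\alpha=\sum(\partial a_\alpha)(x-x_0)^\alpha-\sum_i(\partial x_{0,i})\frac{\partial}{\partial x_i}\sum a_\alpha(x-x_0)^\alpha .$$
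This action obeys the chain rule. If $\partial$ is extended to $K$ coefficientwise, it also commutes with re-expansion.

For a formal excursion $\gamma$ over $k$, we define the formal vector field $\xi_\partial=(D\gamma)^{-1}\partial\gamma$ at the source. Differentiating \eqref{cross} gives
\begin{equation}\label{variation}
\partial S=(\partial_sS)\,\xi^s,\qquad \partial U=(\partial_sU)\,\xi^s-\xi^u,
\end{equation}
where $\xi=\xi_\partial$ is evaluated at $(s,U(s,u))$. We set
$$\g^-(\gamma)=\{\xi_\partial:\ \partial\text{ a derivation of }k\},\qquad \g^+(\gamma)=\gamma_*\g^-(\gamma),$$
and let $\h^\pm(\gamma)$ be the spaces of their $f$-components.

Values prescribed on the coordinates come from a derivation if and only if they satisfy the differentials of all polynomial relations among the coordinates. So these four spaces are closed in the adic topology and are defined over $\R(\gamma)$. By \eqref{variation}, the space $j^r\g^\pm(\gamma)$ of $r$-jets has dimension equal to the transcendence degree of the coordinates of order at most $r$. The same holds for $j^r\h^\pm(\gamma)$ and the $f$-coordinates.

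We call $\gamma$ \emph{maximal} if, for every $r$, both $\dim j^r\g^-(\gamma)$ and $\dim j^r\h^-(\gamma)$ are the largest possible among all formal excursions over all fields.

For a space $\mathfrak a$ of formal vector fields over $k$ at $x_0$, and a point $x\equiv x_0\pmod\m$, let $\mathfrak a[x]$ be the closed $K$-span of their re-expansions at $x$. Reduction modulo $\m$ shows that
\begin{equation}\label{semi}
\dim_Kj^r\mathfrak a[x]\ \ge\ \dim_kj^r\mathfrak a .
\end{equation}

\begin{lemma}\label{key}
Let $\gamma_1,\gamma_2$ be independent and let $\gamma=\gamma_2t\gamma_1$. Let $x_1$ and $x_2=tx_1$ be the images of the source of $\gamma$ under $\gamma_1$ and $t\gamma_1$. Then
$$t_*\g^+(\gamma_1)[x_1]\ \subset\ (t\gamma_1)_*\g^-(\gamma)\ \supset\ \g^-(\gamma_2)[x_2].$$
If $\gamma_i$ is maximal, then $\gamma$ is maximal, the inclusion involving $\gamma_i$ is an equality, and so is \eqref{semi} for this space. The same holds for $\h$. Maximal formal excursions exist.
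\end{lemma}

\begin{proof}
Extend a derivation $\partial$ of $k$ to $K$. By the chain rule,
$$(t\gamma_1)_*\xi_\partial(\gamma)=(t\gamma_1)_*\xi_\partial(\gamma_1)+\xi_\partial(\gamma_2).$$
By independence, $\partial$ can be arbitrary on one of the fields $\R(\gamma_i)$ and zero on the other. This gives the inclusions. By \eqref{semi}, all jet dimensions for $\gamma$ are at least those for $\gamma_1$ and for $\gamma_2$. Since $\gamma$ is a formal excursion by Lemma \ref{compose}, they cannot exceed the maximal ones. This gives the equalities.

Composing independent formal excursions, we can thus attain any finite number of the maxima at once. An ultraproduct attains all of them, since it preserves algebraic independence of a given finite set of coordinates.
\end{proof}

A Lie algebra of formal vector fields is \emph{transitive} if its values at the center span the tangent space.

\begin{lemma}\label{lie}
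Let $\gamma$ be maximal. Then $\g^\pm(\gamma)$ and $\h^\pm(\gamma)$ are Lie algebras, stable under all derivations of $k$. The algebras $\h^\pm(\gamma)$ are transitive.
\end{lemma}

\begin{proof}
Let $\partial$ be a derivation of $k$. Take a maximal $\gamma_1$ independent of $k$, and extend $\partial$ so that it vanishes on $\R(\gamma_1)$. By Lemma \ref{key} with $\gamma_2=\gamma$,
$$\g^-(\gamma)[x_2]=t_*\g^+(\gamma_1)[x_1].$$
The right side is the closed span of fields annihilated by $\partial$, so it is stable under $\partial$. Hence, for $\xi\in\g^-(\gamma)$, the re-expansion of $\partial\xi$ lies in $\g^-(\gamma)[x_2]$. Apply \eqref{semi} to the span of $\g^-(\gamma)$ and $\partial\xi$. Since \eqref{semi} is an equality for $\g^-(\gamma)$, we get $j^r\partial\xi\in j^r\g^-(\gamma)$ for all $r$. Thus $\partial\xi\in\g^-(\gamma)$. The argument for $\g^+$ is symmetric.

Differentiating $\partial\gamma=D\gamma\,\xi_\partial$ gives
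$$\xi_{[\partial',\partial]}=\partial'\xi_\partial-\partial\xi_{\partial'}+[\xi_\partial,\xi_{\partial'}],$$
so $\g^-(\gamma)$ is closed under brackets. The statements for $\h$ follow by projection.

By mixing, the pairs formed by the $f$-source and the $f$-target of true excursions are dense in an open subset of $\R^d$. So in a suitable ultraproduct these $d$ coordinates are algebraically independent. By maximality, $\dim j^0\h^\pm(\gamma)=d$.
\end{proof}

We need a standard consequence of transitivity. Let $\O=k[[x-x_0]]$ be the ring of series in $d$ variables. By a sub-bundle we mean a direct summand of a free $\O$-module of finite rank.

\begin{lemma}\label{trivial}
Let a transitive Lie algebra $\h$ act by Lie derivatives on a free $\O$-module of finite rank. There is a trivialization, compatible with tensor operations, in which all invariant submodules and all equivariant $\O$-linear maps are constant. In particular, invariant submodules are sub-bundles.
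\end{lemma}

\begin{proof}
Choose $\xi_1,\dots,\xi_d\in\h$ with independent values, and let $\phi_y=\exp\sum y_i\xi_i$. Then $y\mapsto\phi_y(x_0)$ is a formal coordinate system, and $\sigma\mapsto(\phi_y^*\sigma)(x_0)$ is a trivialization. It takes an invariant submodule with fiber $\Sigma_0$ into $\Sigma_0[[y]]$, and onto it by Nakayama's lemma. Apply this to graphs to treat maps.
\end{proof}

In particular, for maximal $\gamma$, the sections $x\mapsto j^r_x\xi$ with $\xi\in\h^\pm(\gamma)$ generate a sub-bundle $\J_r^\pm(\gamma)$ of the bundle of $r$-jets of vector fields. Its fiber at $x$ is $j^r\h^\pm(\gamma)[x]$.

We call a point of $V_f^u$ or $V_f^s$ over $k$ \emph{generic} if its coordinates are algebraically independent over $\R$.

\begin{lemma}\label{rational}
For maximal $\gamma$, the algebra $\h^-(\gamma)$ depends only on the $f$-source $u$ and is defined over $\R(u)$. We denote it by $\h^-_u$. Similarly, $\h^+(\gamma)=\h^+_s$, where $s$ is the $f$-target.

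Every formal excursion with generic $f$-source $u$ and generic $f$-target $s$ takes $\h^-_u$ to $\h^+_s$.
\end{lemma}

\begin{proof}
We consider only $f$-components. Let $\gamma_1,\gamma_2$ be maximal and independent, let $s$ be the target of $\gamma_1$, and let $u$ be the source of $\gamma_2$. For $w=(w^s,w^u)$ put
$$x_1(w)=\big(s+w^s,\,Q(u+w^u)\big),\qquad x_2(w)=t\,x_1(w)=\big(Q(s+w^s),\,u+w^u\big).$$
We claim that, identically in $w$,
\begin{equation}\label{glue}
t_*\J^+_r(\gamma_1)\big(x_1(w)\big)=\J^-_r(\gamma_2)\big(x_2(w)\big).
\end{equation}
This equality amounts to the vanishing of finitely many series in $\mathfrak o[[w]]$. The points in Lemma \ref{key} correspond to some $w_0\in\m^d$, and by that lemma the series vanish to infinite order at $w_0$. Re-expansion at $w_0$ is an automorphism of $\mathfrak o[[w]]$, so they vanish identically.

The substitution $x=x_2(w)$ is injective on power series over $k$ centered at $(0,u)$, since each power of $q$ collects only finitely many monomials in the stable variables. So the right side of \eqref{glue} determines $\J_r^-(\gamma_2)$, while the left side involves $\gamma_2$ only through $u$. Choosing $\gamma_1$ independent of two given maximal formal excursions with the same source, we see that they have the same $\h^-$. Take $k$ algebraically closed. Then $\h^-(\gamma_2)$ is fixed by all automorphisms of $k$ over $\R(u)$, so it is defined over $\R(u)$. The case of $\h^+$ is symmetric.

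Now let $\gamma$ have generic source $u$ and generic target $s$. Take a maximal $\gamma_1$ with target $s$, and then a maximal $\gamma_2$ independent of both. By Lemma \ref{key}, the composition $\gamma_2t\gamma$ is maximal. Its source $u'$ is congruent to $u$ modulo $\m$, and
$$\gamma_*\,j^r\h^-_{u'}=t^*\J_r^-(\gamma_2)(tx)=\J^+_r(\gamma_1)(x),\qquad x=\gamma(0,u').$$
The second equality is \eqref{glue}. The subspace $j^r\h^-_u$ is a rational function of $u$ with real coefficients, so it is regular at the generic point $u$. Reducing modulo $\m$ gives $\gamma_*j^r\h^-_u=j^r\h^+_s$.
\end{proof}

\subsection{Consequences of the periodic data}
In this subsection $h$ preserves the periodic data, and $\gamma$ is maximal with source $x_0$. We write $\g=\g^-(\gamma)$ and $\h=\h^-(\gamma)$. We let
$$I=\{\xi\in\g:\ \xi_g=0\},$$
and view $I$ as an ideal of $\h$.

\begin{lemma}\label{exp}
For $\xi_0,\dots,\xi_l\in\g$, the map $\gamma\circ\exp\sum\e_i\xi_i$ is a formal excursion with coordinates in $k[[\e_0,\dots,\e_l]]$.
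\end{lemma}

\begin{proof}
Let $P_0$ be a polynomial identity of excursions. Define inductively
$$P_{j+1}(\gamma;\eta,\eta_1,\dots,\eta_j)=\frac{d}{d\e}\Big|_{\e=0}P_j(\gamma\circ\exp\e\eta;\ \eta_1,\dots,\eta_j).$$
The variation of the coordinates is given by \eqref{variation}. So $P_j$ is a real polynomial in the coordinates of $\gamma$ and the Taylor coefficients of the $\eta_i$ at the source, and it is multilinear in the $\eta_i$. For $\eta=\xi_\partial$ we have
$$\partial\big(P_j(\gamma;\eta_1,\dots,\eta_j)\big)=P_{j+1}(\gamma;\eta,\eta_1,\dots,\eta_j)+\sum_iP_j(\gamma;\eta_1,\dots,\partial\eta_i,\dots,\eta_j).$$
By Lemma \ref{lie} and induction, all $P_j$ vanish when their arguments lie in $\g$. They give the Taylor coefficients of $P_0(\gamma\circ\exp\sum\e_i\xi_i)$.
\end{proof}

\begin{lemma}\label{nil}
If $\xi\in I$ vanishes at $x_0$, then its linear part is nilpotent.
\end{lemma}

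\begin{proof}
Let $x\equiv x_0$ be the fixed point of $t\gamma$, and let $R$ be the return matrix. Choose $\xi_1,\dots,\xi_l\in I$ whose values at $x_0$ form a basis of the space of values of $I$. By Lemma \ref{trivial}, the ideal $I$ generates a sub-bundle of the tangent bundle. Hence there are $c_i\in\m$ such that $\zeta=\xi-\sum c_i\xi_i$ vanishes at $x$. Its linear part $Z$ at $x$ reduces modulo $\m$ to the linear part of $\xi$ at $x_0$.

Apply Lemma \ref{compose}(b) to the cycle of length $j$ consisting of $\gamma\circ\exp(\e_0\xi+\sum\e_i\xi_i)$ and $j-1$ copies of $\gamma$. Its $g$-component does not depend on the $\e_i$. So the trace of the $f$-component of its return matrix, which is an element of $K[[\e_0,\dots,\e_l]]$, is constant.

Substitute $\e_0=\e$ and $\e_i=-c_i\e$. Since $\exp\e\zeta$ fixes $x$, the orbit of $x$ still solves the equations \eqref{junction}, and by uniqueness it is the periodic orbit of the cycle. Thus
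$$\tr\big(R_f^{\,j}e^{\e Z}\big)=\tr R_f^{\,j}\qquad\text{for all }j\ge1.$$
As $R_f$ is invertible, the identity matrix is a linear combination of its positive powers. Hence $\tr e^{\e Z}=d$, and $Z$ is nilpotent. So is its reduction.
\end{proof}

\begin{proposition}\label{direction}
If $\dim j^0\g>d$, then there are $\xi\in\h$ with $\xi(x_0)\ne0$ and $m\ge1$ such that, for every $\eta\in\h$,
\begin{equation}\label{star}
\big((\ad\xi)^i\eta\big)(x_0)=0\ \text{ for }0\le i<m\quad\Longrightarrow\quad\big((\ad\xi)^m\eta\big)(x_0)=0 .
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $I\ne0$. Brackets with elements of the transitive algebra $\h$ lower the order of vanishing, so the space of values of $I$ at $x_0$ is nonzero. The linear parts of the elements of $I$ vanishing at $x_0$ preserve this space. By Lemma \ref{nil} they form a Lie algebra of nilpotent matrices. By Engel's theorem, they all annihilate some nonzero value $v=\xi(x_0)$ with $\xi\in I$. If $\eta\in\h$ and $\zeta=[\xi,\eta]\in I$ vanishes at $x_0$, then $[\xi,\zeta](x_0)=D\zeta(x_0)v=0$. So \eqref{star} holds with $m=2$.

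Now suppose that $I=0$. Since $\dim j^0\g>d$, there is $\xi\in\g$ with $\xi_g(x_0)=0$ and $\xi_f(x_0)\ne0$. The closed subspaces $\g_r=\{\eta\in\g:j^r\eta_g=0\}$ decrease and have zero intersection. By linear compactness of spaces of formal series, their images under $\eta\mapsto\eta_f(x_0)$ stabilize at the image of the intersection. So for some $r$, this map vanishes on $\g_r$.

Since $\xi_g(x_0)=0$, the subspace $\g_r$ is invariant under $\ad\xi$. Hence all the maps $\eta\mapsto((\ad\xi)^i\eta)_f(x_0)$ vanish on $\g_r$, which has finite codimension. The intersections of their kernels therefore stabilize, and \eqref{star} holds for $\xi_f$ and some $m$.
\end{proof}

\subsection{The formal foliation}
We use Gabber's theorem \cite{Ga}: {\it if $\mathcal D$ is a filtered $\mathbb Q$-algebra such that $\gr\mathcal D$ is commutative and Noetherian, and $\mathcal M$ is a finitely generated $\mathcal D$-module with a good filtration, then the radical of the annihilator of $\gr\mathcal M$ is closed under the Poisson bracket.}

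\begin{lemma}\label{foliation}
To a closed transitive Lie algebra $\h$ of formal vector fields over $k$ one can associate an involutive $\h$-invariant sub-bundle $\W$ of the tangent bundle and an integer $n\ge1$ such that:
\begin{itemize}
\item[(a)] if $\eta\in\h$ has zero $(n-1)$-jet along the leaf of $\W$ through $x_0$, then it has zero $n$-jet along this leaf;
\item[(b)] the construction is independent of coordinates and commutes with extensions of $k$, and $\W$ is stable under every derivation of $k$ that preserves $\h$;
\item[(c)] $\W\ne0$ if \eqref{star} holds for some $\xi\in\h$ with $\xi(x_0)\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\W$ be any involutive invariant sub-bundle. Let $\mathcal D$ be the ring of differential operators generated by $\O$ and $\W$, so that $\gr\mathcal D=\operatorname{Sym}_\O\W$. Let $\mathcal M$ be the quotient of $\mathcal D^d$ by the submodule of operators that annihilate all fields in $\h$, with the quotient filtration. Let $\mathfrak a$ be the annihilator of $\gr\mathcal M$, and let $\W'\subset\W$ be the degree one part of $\sqrt{\mathfrak a}$.

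By Gabber's theorem, $\W'$ is involutive. Lie derivatives along $\h$ preserve $\mathfrak a$, as do the derivations of $k$ that preserve $\h$ and $\W$. In characteristic zero they also preserve $\sqrt{\mathfrak a}$, and hence $\W'$.

In the trivialization of Lemma \ref{trivial}, the graded objects $\gr\mathcal M$, $\mathfrak a$ and $\sqrt{\mathfrak a}$ are constant. The fiber of $\gr_m\mathcal M$ is dual to the space $\mathfrak s_m$ of degree $m$ terms of those restrictions of fields in $\h$ to the leaf through $x_0$ that have zero $(m-1)$-jet. Since $\gr\mathcal M$ is generated in degree zero, the fiber of $\W'$ is
$$\{v\in\W(x_0):\ \text{for some }m,\ \ a(v)=0\text{ for all }a\in\mathfrak s_m\}.$$
The passage from $\W$ to $\W'$ commutes with field extensions, because radicals do in characteristic zero.

Start with the whole tangent bundle and repeat this operation until $\W'=\W$. Then $\mathfrak a$ contains $\operatorname{Sym}^n\W$ for some $n\ge1$, so $\mathfrak s_n=0$. This proves (a) and (b).

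For (c), suppose that $v=\xi(x_0)$ lies in $\W(x_0)$ at some step. Since $\xi$ preserves $\W$, it is tangent to the leaf through $x_0$. Let the restriction of $\eta\in\h$ to this leaf have zero $(m-1)$-jet and degree $m$ term $a$. Then $(\ad\xi)^i\eta$ vanishes at $x_0$ for $i<m$, and $((\ad\xi)^m\eta)(x_0)=m!\,a(v)$. By \eqref{star} we get $a(v)=0$. Thus $v\in\W'(x_0)$, and $v$ survives every step.
\end{proof}

\subsection{Proof of Proposition \ref{extension}}
Shrinking $D^\pm$, we choose projections onto $E^\pm$ with bounded derivatives of every order. We work in a small box with local product structure around $z_0$, inside a coordinate chart. We trivialize the bundle there as $\R^l\times\R^{l'}$, with $E^-(z_0)=\R^l\times0$. Then $E^-$ is the graph of a matrix function $e^-$.

A \emph{$u$-leaf of age $m$} is an unstable plaque of the box contained in $f^m(D^-)$. An \emph{$s$-leaf of age $m$} is a stable plaque contained in $f^{-m}(D^+)$. The cocycle transports $E^\mp$ and the projections to these leaves. We denote the results by $E$ and $\Pi$. By assumption, the two definitions of $E$ agree wherever a $u$-leaf meets an $s$-leaf. We use two facts.

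\begin{itemize}
\item[(i)] Along a leaf of age $m$ we have $\|\Pi\|_{C^\kappa}\le C_\kappa e^{bm}$, where $b$ depends on $\A$ but \emph{not} on $\kappa$.
\item[(ii)] For large $m$, every point near $z_0$ is within $Ce^{-cm}$ of a $u$-leaf and of an $s$-leaf of age $m$, where $c>0$ depends only on $f$.
\end{itemize}

For (i), note that along a $u$-leaf $\Pi$ is a product of $2m+1$ factors, each a fixed smooth map composed with some $f^{-i}$. The derivatives of $f^{-i}$ along unstable leaves are bounded uniformly in $i$, so the Leibniz rule gives the bound. For (ii), a fixed iterate of $D^-$ crosses every local stable manifold, and further iterates contract stable distances. The case of $s$-leaves is symmetric.

For small $\rho$, a \emph{$\rho$-leaf} is a leaf of age at most $(2/c)\log(1/\rho)$. A \emph{$\rho$-node} is an intersection point of two $\rho$-leaves of different types. The $\rho$-leaves of each type are $O(\rho^2)$-dense, and on them $\|\Pi\|_{C^\kappa}\le C_\kappa\rho^{-a}$, where $a=2b/c$. We fix integers $r_0>\max(2a,\ell)$ and $L\ge r_0+a$.

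For a matrix polynomial $P$, let $H(x,\rho,P,\e)$ be the following statement: at every $\rho$-node in the ball $B(x,\rho)$, the space $E$ is the graph of a matrix $e$ with $|e-P|\le\e$. We write $\hat P$ for the block column $(\mathrm{Id},P)$. If $\psi=(\psi_1,\psi_2)=(\mathrm{Id}-\Pi)\hat P$ is small and $P$ is bounded, then the columns of $\hat P-\psi$ span $E$. Hence $E$ is a graph, and
\begin{equation}\label{graph}
e-P=\chi\,(\mathrm{Id}-\psi_1)^{-1}=\chi+O(|\psi|^2),\qquad\text{where }\chi=P\psi_1-\psi_2 .
\end{equation}

\medskip
\noindent{\bf The initial estimate.} Let $z\in D^-$ be near $z_0$, and let $y\in B(z,2\rho)$ be a $\rho$-node. Its $s$-leaf crosses $D^-$ at a point within $C\rho$ of $y$. Along this leaf, $(\mathrm{Id}-\Pi)\hat e^-$ has zero $L$-jet at the crossing point, by assumption. By (i), it is $O(\rho^{L+1-a})$ at $y$. Let $P$ be the Taylor polynomial of $e^-$ at $z$ of degree $r_0$. By \eqref{graph},
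\begin{equation}\label{initial}
|e(y)-P(y)|\le C\rho^{r_0+1}.
\end{equation}
So for a small fixed $\rho_0$, the statement $H(x,\rho_0,P,\rho_0^{r_0+1/2})$ holds for all $x$ in $\Omega=B(z_0,\rho_0)$.

\medskip
\noindent{\bf The improvement step.} {\it For each $r\ge r_0$ there are $\theta\in(0,1/8)$ and $C$ such that the following holds for all small $\rho$ and all $x$ near $z_0$. Suppose that $H(x,\rho,P,\e)$ holds, where $\deg P\le r$, $|P|\le1$ on $B(x,\rho)$, and $\rho^{r+1/2}\le\e\le\rho^{r_0}$. Then $H(x,\theta\rho,P',\theta^{r+1/2}\e)$ holds for some $P'$ of degree at most $r$ with $|P'-P|\le C\e$ on $B(x,\rho)$.}

\smallskip
Fix an integer $\kappa>3r+a+1$. We use affine coordinates centered at $x$, adapted to $E^s(x)\oplus E^u(x)$, and rescaled by $1/\rho$. As $\rho\to0$, the leaves meeting $B(x,\rho)$ become graphs of slope $o(1)$ over the coordinate planes. Below, the terms $o(1)$ may depend on $\theta$.

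Consider a $\theta\rho$-leaf meeting $B(x,\rho/2)$. Suppose that $|e-P|\le C\e$ on a net which is $o(\rho)$-dense in a ball of this leaf of radius comparable to $\rho$. In the original scale, the derivatives of $P$ are $O(\rho^{-r})$. So by (i), the derivatives of order $\kappa$ of $\psi$ and $\chi$ along the leaf are $O(\rho^{-a-2r})$. Hence, in $B(x,\rho)$, both $\psi$ and $\chi$ differ from polynomials of degree less than $\kappa$ in the leaf parameter by $O(\rho^{\kappa-a-2r})=o(\e)$.

On the net we have $\psi=O(\rho^{-a}\e)$. A polynomial of bounded degree is controlled by its values on a fine net, so this bound holds on the whole leaf in $B(x,\rho)$. Since $\rho^{-2a}\e\to0$, formula \eqref{graph} gives $e-P=\chi+o(\e)$ there. Thus, on the leaf, $(e-P)/\e$ is within $o(1)$ of a polynomial of degree less than $\kappa$. This polynomial is bounded on the net, so its rescaled coefficients are bounded independently of $\theta$.

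We apply this first to the $\rho$-leaves meeting $B(x,\rho/2)$, with the $\rho$-nodes as the net. We then apply it to the $\theta\rho$-leaves meeting $B(x,\rho/4)$, with their intersections with $\rho$-leaves of the other type as the net.

Fix a finite interpolation set for polynomials of degree less than $\kappa$ near the origin of the unstable coordinate plane. Choose $\rho$-leaves of stable type passing within $o(1)$ of its points. On each $u$-leaf considered above, Lagrange interpolation expresses $(e-P)/\e$, up to $o(1)$, through its values on these $s$-leaves. Hence there is a single polynomial $T_0$ in all the variables, of degree less than $2\kappa$ and with coefficients bounded independently of $\theta$, such that $(e-P)/\e=T_0+o(1)$ at all $\theta\rho$-nodes in $B(x,\theta\rho)$.

Let $T$ be the part of $T_0$ of degree at most $r$. Then $|T_0-T|\le C'\theta^{r+1}$ on $B(x,\theta\rho)$, with $C'$ independent of $\theta$. Choose $\theta$ so that $C'\theta^{1/2}<1/2$. Then $P'=P+\e T$ has the required properties for small $\rho$.

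\medskip
\noindent{\bf Conclusion.} We iterate the step with $r=r_0$, starting from $\rho_0$, at every $x\in\Omega$. Given $r>r_0$, we switch to the step with this $r$ at a small scale independent of $x$. The resulting polynomials converge to a polynomial $P_x$ of degree at most $r$. Along a geometric sequence of scales $\rho_i$, we have
$$|e-P_x|\le C_r\rho_i^{\,r+1/2}\quad\text{at all $\rho_i$-nodes in }B(x,\rho_i).$$
If $|x-x'|\le\rho_i/2$, then $P_x-P_{x'}=O(\rho_i^{\,r+1/2})$ on a fine net in $B(x,\rho_i/2)$, and hence on this ball. These are Whitney's conditions, so $x\mapsto P_x(x)$ is $C^r$ with Taylor polynomials $P_x$. This function equals $e$ at every node. Nodes are dense, so it is independent of $r$ and is smooth.

Thus $E$ extends to a smooth sub-bundle over $\Omega$. By \eqref{initial}, it has the same $\ell$-jet as $E^-$ along $D^-$ near $z_0$. For any $j\ge0$, the points $x$ such that both $x$ and $f^jx$ lie on $u$-leaves are dense in $\Omega\cap f^{-j}\Omega$. At such points $\A^jE(x)=E(f^jx)$, by construction. Therefore $E$ extends by invariance to the open dense set $\bigcup_{j\in\mathbb Z}f^j\Omega$. \qed

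\subsection{Smoothness of the conjugacy}

\begin{lemma}\label{bootstrap}
If $h$ is smooth on an open subset of one unstable leaf, then it is uniformly smooth along all unstable leaves. The same holds for stable leaves.
\end{lemma}

\begin{proof}
Let $h_x$ be the restriction of $h$ to the $\delta$-ball about $x$ in $W^u(x)$, written in exponential charts of the leaves. Let $\omega=\sup_x\|h_x\|_{C^0}$, so that $\omega\to0$ as $\delta\to0$. Fix a large $r$ and set $N(x)=\sup|D^rh_x|$. If $h_x$ is smooth, the interpolation inequality gives
$$\sup|D^ih_x|\le C\big(\omega^{1-i/r}N(x)^{i/r}+\omega\delta^{-i}\big),\qquad 0<i<r,$$
with $C$ independent of $\delta$.

We differentiate the identity $h=g^n\circ h\circ f^{-n}$ along the leaf $r$ times. The term containing $D^rh_x$ is at most $C\Lambda^n\nu^{nr}N(x)$, where $\Lambda$ bounds $\|Dg\|$ and $\nu<1$ bounds the contraction of $f^{-1}$ on $E^u$. Every other term contains a product of derivatives of $h_x$ of orders less than $r$ and of total order at most $r$. If the total order is $r$, there are at least two factors. By interpolation, the sum of these terms is at most $C_n\omega N(x)$ plus a sublinear function of $N(x)$.

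Take $r$ such that $\Lambda\nu^r<1$, then $n$ large, and then $\delta$ small. We obtain
$$N(f^nx)\le\tfrac12N(x)+C'.$$
We may assume that $N$ is bounded on a small unstable disc. Then it is uniformly bounded on the union of the images of this disc under $f^{nj}$, $j\ge0$. This union is dense and $h$ is continuous, so $h$ is uniformly $C^{r-1}$ along all unstable leaves.
\end{proof}

\begin{lemma}\label{small}
If $\dim j^0\g^-(\gamma)=d$ for a maximal $\gamma$, then $h$ is a $C^\infty$ diffeomorphism.
\end{lemma}

\begin{proof}
Any $d+1$ coordinates of order zero satisfy a polynomial identity on all excursions. Otherwise an ultraproduct would contradict maximality. So the set of pairs (target, source) has Zariski closure of dimension at most $d$.

By mixing, this set is dense in $\Gamma^s\times\Gamma^u$, where $\Gamma^s$ and $\Gamma^u$ are the graphs of $h$ over small neighborhoods of $p$ in $W^s(p)$ and $W^u(p)$. The Zariski closures of $\Gamma^s$ and $\Gamma^u$ have dimensions at least $\dim E^s$ and $\dim E^u$, so equality holds for both. Hence each coordinate function of $h$ on these neighborhoods is a continuous root of a nonzero polynomial with polynomial coefficients. Such a root is analytic on an open dense set. The same applies to $h^{-1}$.

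By Lemma \ref{bootstrap}, $h$ and $h^{-1}$ are uniformly smooth along the stable and unstable foliations. Journ\'e's lemma \cite{J} states that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose that $h$ is not a $C^\infty$ diffeomorphism. By Lemmas \ref{lie} and \ref{small}, $\dim j^0\g^-(\gamma)>d$ for maximal $\gamma$. By Proposition \ref{direction} and Lemma \ref{foliation}, the isomorphic algebras $\h^-_u$ and $\h^+_s$ determine nonzero formal foliations $\W^-$ and $\W^+$, defined over $\R(u)$ and $\R(s)$, and a common integer $n$.

Let $\Sigma^\pm$ denote either $\W^\pm$ or $\J_n^\pm$. Let $L$ be given by Proposition \ref{extension} for $\ell=n+1$ and for both cocycles induced by $f$ on $TM$ and $J^nTM$.

The formal sub-bundle $\Sigma^-$ is stable under the derivations $\partial/\partial u_i$. So when it is written as a graph, its graph function is annihilated by them. This means that the graph function is the Taylor expansion at the generic point $(0,u)$ of a series
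$$\sum_\beta e_\beta(x^u)\,(x^s)^\beta$$
with real rational functions $e_\beta$. Truncating at $|\beta|\le L$ gives a smooth sub-bundle $E^-$ near the complement of an algebraic hypersurface in $V_f^u$. We define $E^+$ near $V_f^s$ in the same way.

By Lemmas \ref{rational} and \ref{foliation}(b), every formal excursion with generic $f$-source and $f$-target takes the $L$-jet of $E^-$ to that of $E^+$. This condition is a finite system of polynomial equations in the coordinates. It follows that it holds for all true excursions whose $f$-source and $f$-target avoid certain algebraic hypersurfaces. Otherwise an ultraproduct of counterexamples, avoiding larger and larger finite unions of hypersurfaces, would be a counterexample with generic source and target.

Choose discs $D^-\subset W^u(p)$ and $D^+\subset W^s(p)$ close to $p$ and avoiding these hypersurfaces. Proposition \ref{extension} gives smooth invariant sub-bundles $W\subset TM$ and $\J\subset J^nTM$ over an open dense invariant set. Their $(n+1)$-jets along a smaller disc $D\subset D^-$ are the specializations of those of $\W^-$ and $\J^-_n$.

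At the generic point, the following properties hold:
\begin{itemize}
\item[(1)] $\W^-$ satisfies the Frobenius condition, and $\J^-_n$ projects onto the tangent space;
\item[(2)] the jets in $\J_n^-$ whose values lie in $\W^-$ restrict to jets tangent to the leaf;
\item[(3)] the spaces of $n$-jets and of $(n-1)$-jets of these restrictions have the same dimension.
\end{itemize}
Here (2) holds because $\h^-_u$ preserves $\W^-$, and (3) follows from Lemma \ref{foliation}(a).

These properties, and the dimension in (3), are expressed by the vanishing or non-vanishing of finitely many polynomials in the $(n+1)$-jets. After shrinking $D$, they hold for $W$ and $\J$ at every point of $D$, and hence on the dense set $\bigcup_jf^j(D)$. By continuity, $W$ is tangent to a smooth foliation $\F$. After passing to a smaller open dense invariant set, $\J$ projects onto $TM$, property (2) holds, and the two restriction maps in (3) have the same constant rank.

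The restrictions in (2) then form a smooth invariant sub-bundle $\mathcal R\subset J^n\F$. It projects onto $T\F$ by (1) and injects into $J^{n-1}\F$ by (3). So $(\F,\mathcal R)$ is an invariant rigid foliation. \qed

\section{An application: typical Anosov diffeomorphisms}

We finish with a transversality argument showing that the second alternative in Theorem \ref{main} is exceptional.

\begin{proposition}
Among the $C^\infty$ transitive Anosov diffeomorphisms of $M$, those that preserve a rigid foliation on an open dense invariant set form a meager set. In particular, Theorem \ref{main} gives periodic data rigidity for all diffeomorphisms outside this set.
\end{proposition}

\begin{proof}
A rigid foliation gives a smooth sub-bundle $\Sigma\subset J^nTM$ over a ball $\Omega$ from a countable base, preserved by all returns to $\Omega$. We take $\Sigma=T\F$ and $n=0$ if $\dim\F<d$, and $\Sigma=\mathcal R$ otherwise. In both cases, the stabilizer of each fiber has positive codimension in the group of $(n+1)$-jets of diffeomorphisms.

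We work in an open set of diffeomorphisms with common hyperbolicity bounds, and take $r$ large in terms of $n$ and these bounds. Fix $\Omega$, $n$, the rank, a bound on the $C^{r,1}$ norm of $\Sigma$, and a compact set of subspaces with the above property containing its fibers. By the Arzel\`a--Ascoli theorem, the diffeomorphisms admitting such a $\Sigma$ form a closed set. Countably many such sets cover the set in question, so it suffices to show that each has empty interior.

After a perturbation, $f$ has a periodic point $z\in\Omega$ with simple non-resonant spectrum, so its return map is smoothly linearizable. In the linearizing chart, $\Sigma$ is the graph of a map from $\Sigma(z)$ to an invariant complement. By invariance and Taylor's formula, the restrictions of this map to the local stable and unstable manifolds are polynomials of degree less than $r$. So the pair of restrictions belongs to a semialgebraic family of some finite dimension $b$.

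Take $b+1$ distinct homoclinic orbits of $z$. Perturbing $f$ near one point of each, away from the orbit of the chart, we can keep these orbits and vary the $(n+1)$-jets of their transition maps independently in open sets. For a given member of the family, invariance imposes a condition of positive codimension on each of the $b+1$ jets. Hence, for a generic choice of the jets, no member of the family is invariant.
\end{proof}

\begin{thebibliography}{GLRH}

\bibitem[Ca]{Ca} S. Campanato. Propriet\`a di una famiglia di spazi funzionali. Ann. Scuola Norm. Sup. Pisa 18 (1964).

\bibitem[CR]{CR} G. Casale, J. Roques. Dynamics of rational symplectic mappings and difference Galois theory. arXiv:0803.3951.

\bibitem[CL]{CL} M. Ceki\'c, T. Lefeuvre. The holonomy inverse problem. J. Eur. Math. Soc. (2025).

\bibitem[Ch]{Ch} K.-T. Chen. Equivalence and decomposition of vector fields about an elementary critical point. Amer. J. Math. 85 (1963).

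\bibitem[DG]{DG} J. DeWitt, A. Gogolev. Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms. arXiv:2309.07323.

\bibitem[Ga]{Ga} O. Gabber. The integrability of the characteristic variety. Amer. J. Math. 103 (1981).

\bibitem[G]{G} A. Gogolev. Smooth conjugacy of Anosov diffeomorphisms on higher-dimensional tori. J. Mod. Dyn. 2 (2008).

\bibitem[GG]{GG} A. Gogolev, M. Guysinsky. $C^1$-differentiable conjugacy of Anosov diffeomorphisms on three dimensional torus. Discrete Contin. Dyn. Syst. 22 (2008).

\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, V. Sadovskaya. Local rigidity for Anosov automorphisms. Math. Res. Lett. 18 (2011).

\bibitem[GL]{GL} A. Gogolev, M. Leguil. Deformation and perturbative rigidity near de la Llave examples. arXiv:2601.08593.

\bibitem[GLRH]{GLRH} A. Gogolev, M. Leguil, F. Rodriguez Hertz. Smooth rigidity for 3-dimensional dissipative Anosov flows. arXiv:2510.23872.

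\bibitem[GRH]{GRH} A. Gogolev, F. Rodriguez Hertz. Smooth rigidity for very non-algebraic Anosov diffeomorphisms of codimension one. arXiv:2105.10539.

\bibitem[Gr]{Gr} M. Gromov. Rigid transformations groups. In: G\'eom\'etrie diff\'erentielle, Travaux en Cours 33, Hermann, 1988.

\bibitem[Gu]{Gu} V. Guillemin. A Jordan--H\"older decomposition for a certain class of infinite dimensional Lie algebras. J. Differential Geom. 2 (1968).

\bibitem[J]{J} J.-L. Journ\'e. A regularity lemma for functions of several variables. Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya. Periodic data rigidity for cocycles and hyperbolic automorphisms. arXiv:2604.13401.

\bibitem[KH]{KH} A. Katok, B. Hasselblatt. Introduction to the modern theory of dynamical systems. Cambridge University Press, 1995.

\bibitem[L]{L} R. de la Llave. Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems. Comm. Math. Phys. 150 (1992).

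\bibitem[M]{M} B. Malgrange. Le groupo\"\i de de Galois d'un feuilletage. Monogr. Enseign. Math. 38 (2001).

\bibitem[MP]{MP} J. Marshall Reber, S. Pavez-Molina. Local smooth rigidity of Anosov diffeomorphisms in $\T^3$. arXiv:2603.29155.

\bibitem[S]{S} V. Sadovskaya. Cohomology of fiber bunched cocycles over hyperbolic systems. Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[W]{W} Z. J. Wang. Global periodic-data rigidity for irreducible toral automorphisms. arXiv:2606.29603.

\end{thebibliography}

\end{document}
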